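\documentclass[reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Balanced embeddings of Calabi--Yau manifolds\\ and the Frobenius morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an $n$-dimensional polarized Calabi--Yau manifold $(X,L)$, or a
canonically polarized manifold, is Chow stable in its embedding by $L^k$ as soon as
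$k\ge C(n)(L^n)^2$. Balanced embeddings therefore exist at one fixed level over the
whole moduli space, arbitrarily close to a large complex structure limit. This makes
Donaldson's theorem uniform for these manifolds, and carries the stability theorems of
Mumford for curves and Gieseker for surfaces to every dimension. The proof is algebraic
and uses the Frobenius morphism. In the last section we deduce the quasi-projectivity of
moduli spaces of canonically polarized manifolds in odd characteristic.
\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this paper is to show that all polarized Calabi--Yau manifolds of a given
dimension and volume have balanced projective embeddings of one and the same level.

Let $L$ be an ample line bundle on a smooth projective variety $X$. For large $k$, a basis
of $H^0(X,L^k)$ embeds $X$ in a projective space, from which $X$ inherits a K\"ahler metric
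and a moment map. Both depend on the basis, and the distinguished bases are the
\emph{balanced} ones (Definition \ref{def:bal}). On an abelian variety the theta functions
form a balanced basis. Nohara \cite{N} used this basis to approximate the flat metric and a
Lagrangian fibration simultaneously, and suggested that projective embeddings could serve
in the same way for Ricci-flat metrics and special Lagrangian fibrations.

On a general Calabi--Yau manifold, special Lagrangian fibrations are expected near a large
complex structure limit \cite{SYZ}. By recent work of Li \cite{Li} and Blum--Liu \cite{BL}
they exist there on most of the volume. So $X$ must be allowed to degenerate, and the first
question is whether balanced embeddings survive. Donaldson \cite{D1} proved that a manifold
with constant scalar curvature and discrete automorphism group has a balanced embedding for
all $k\ge k(X)$. His proof perturbs the given metric, and the level $k(X)$ depends on its
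geometry. It gives no bound when the metric collapses. Bases balanced with respect to the
Calabi--Yau volume form \cite{D2}, which have lately been studied near the large complex
structure limit \cite{BH}, are a different notion. They always exist, and say nothing about
the stability of $X$.

The same question is an old one in the theory of moduli. Existence of a balanced embedding
is equivalent to Chow polystability (Zhang \cite{Z}, see also Luo \cite{Luo}). To construct a
moduli space as Mumford proposed, one needs a single $k$ for which all the varieties in
question are stable. This was proved by Mumford \cite{Mu} for curves, by Gieseker \cite{G}
for surfaces of general type, and by Kempf \cite{Ke} for abelian varieties. In higher
dimension Viehweg \cite{V} constructed the moduli spaces in characteristic zero by a method
that avoids the Hilbert--Mumford criterion. Donaldson's theorem does not supply a common
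$k$. For each $k$ the stable locus is open, but these loci are not known to increase with
$k$, so Noetherian induction does not apply. Nor can one argue by compactness, because the
natural singular limits can be unstable for all large $k$ (see \cite{WX}). To our knowledge
the existence of a common $k$ has remained open in higher dimension.

\begin{thm}\label{thm:intro}
For each $n$ there is a constant $C(n)$ with the following property. Let $X$ be a smooth
complex projective variety of dimension $n$ and $L$ an ample line bundle. Assume that $K_X$
is numerically trivial, or that $L=K_X$. Then for every
\[
  k\ \ge\ C(n)\,(L^n)^2
\]
the embedding of $X$ by $H^0(X,L^k)$ is Chow stable. In particular $H^0(X,L^k)$ has a
balanced basis, unique up to scalars and unitary transformations.
\end{thm}

A more precise statement, valid in every characteristic other than $2$, is Theorem
\ref{thm:main}. The proof uses no analysis, so it also gives an algebraic proof of the
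stability part of Donaldson's theorem for these manifolds.

The idea is as follows. Chow stability compares the weights of a basis of $H^0(X,L^k)$ with
the asymptotic weights that they induce in high degree. In characteristic $p$ the two levels
can be compared directly. For $q=p^e$, the $q$-th powers of the basis, multiplied by the
monomials in $n$ general pencils, are linearly independent, and they span all but a fraction
$O(1/k)$ of the sections in their degree. To first order, what they miss is one half of the
jets along the ramification divisor of the pencils. This accounts exactly for the term
$K_X/2$ in the Riemann--Roch formula. Many of the monomials can moreover be replaced by
combinations that vanish where the sections of lowest weight vanish. This produces a gain of
relative size $1/k$, which beats the remaining errors.

Some ingredients have precedents. Comparing ordinary powers with Frobenius powers is a known
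way to prove Lech's inequality in a regular local ring (see \cite{Ku,WY}), and the relevance
of that inequality to stability was pointed out by Mumford \cite{Mu}. On irregular varieties
Pardini \cite{Pa} used isogenies for a similar purpose. The gain plays the part that Tian's
$\alpha$-invariant \cite{T} and log discrepancies \cite{O} play for K-stability. What is
needed in addition is a count that is exact to second order at a fixed level $k$.

The paper is arranged as follows. Section 2 collects the facts on stability and volumes that
we use. In Section 3 we describe the sections spanned by Frobenius powers. Section 4 contains
the precise form of the main theorem and its proof. In Section 5 we apply it to moduli spaces
in arbitrary characteristic $\ne2$.

\section{Basic facts on stability}

Varieties are defined over an algebraically closed field. From now on line bundles are
written additively, pull-backs are omitted from the notation, and $\equiv$ denotes numerical
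equivalence.

\subsection{Volumes and integral closures}

Let $Y$ be a normal projective variety of dimension $r$, and put
$\vol(A)=\limsup_q r!\,q^{-r}h^0(qA)$. The following facts hold in any characteristic.
\begin{enumerate}
\item[(V1)] If $A$ is nef, then $h^0(qA)=q^rA^r/r!+O(q^{r-1})$ \cite[Proposition 1.31]{De}.
\item[(V2)] The function $\vol^{1/r}$ is concave on the big cone \cite[Section 4]{LM}.
\item[(V3)] A product of nef classes does not decrease if a factor $A$ is replaced by a nef
$A'$ with $A'-A$ effective.
\end{enumerate}

\begin{lem}\label{lem:vol}
Let $r\ge2$, let $A$ be nef and big, and let $R$ be nef. Then
\[
 \vol(A-R)\le A^r-rA^{r-1}R+\binom r2\frac{(A^{r-1}R)^2}{A^r}.
\]
\end{lem}

\begin{proof}
For $x\le0$ we have $\vol(A-xR)=(A-xR)^r$. By (V2), the function $\vol(A-xR)^{1/r}$ lies
below its tangent line at $x=0$ wherever it is positive. Hence
$\vol(A-R)\le A^r(1-y)_+^r$ with $y=A^{r-1}R/A^r$. Finally
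$(1-y)_+^r\le1-ry+\binom r2y^2$ for all $y\ge0$.
\end{proof}

Let $X$ be smooth and projective, and let $\cI$ be a non-zero ideal sheaf on $X$ or on
$X\times\PP^1$. On its normalized blow-up, $\cI$ becomes the ideal of an effective Cartier
divisor $\cE$. A section $s$ of a line bundle lies in the integral closure
$\overline{\cI^q}$ if and only if its pull-back vanishes on $q\cE$. Equivalently,
$v(s)\ge q\,v(\cI)$ for every divisorial valuation $v$. We call the images in $X$ of the
generic points of the components of $\cE$ the \emph{centers} of $\cI$. They are finite in
number. If $\gamma$ is a section of a line bundle on $X$ that vanishes at no center of $\cI$,
then
\begin{equation}\label{eq:unit}
 \gamma s\in\overline{\cI^q}\iff s\in\overline{\cI^q}.
\end{equation}

\subsection{Balanced bases and Chow stability}

Let $\dim X=n$, let $kL$ be very ample, and put
\[
 d=L^n,\qquad V=H^0(X,kL),\qquad N=\dim V.
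\]

\begin{df}\label{def:bal}
Over $\mathbb C$, a basis $s_1,\dots,s_N$ of $V$ is \emph{balanced} if the matrix
\[
 \int_X\frac{s_\alpha\bar s_\beta}{\sum_\nu|s_\nu|^2}\,\omega_{\mathrm{FS}}^n
\]
is scalar, where $\omega_{\mathrm{FS}}$ is the Fubini--Study form defined by the basis.
\end{df}

We call $(X,kL)$ \emph{Chow stable} if the Chow form of $X\subset\PP^{N-1}$ has a closed
orbit and a finite stabilizer under $SL_N$.

\begin{thm}[Zhang \cite{Z}]\label{thm:Z}
If $(X,kL)$ is Chow stable, then $V$ has a balanced basis, unique up to scalars and unitary
transformations.
\end{thm}

A \emph{weighted basis} is a basis $s_1,\dots,s_N$ of $V$ together with integers
$0=c_1\le\dots\le c_N$. Let $t$ be the affine coordinate on $\PP^1$, and let $F$ be the class
of a fiber of $X\times\PP^1\to\PP^1$. The sections $t^{c_\alpha}s_\alpha$ generate an ideal
$\cI_c$ on $X\times\Aff^1$ with zero set in $\{t=0\}$, which we extend trivially to
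$X\times\PP^1$. With $\cE$ as above, put
\[
 e(c)=-(kL-\cE)^{n+1}.
\]

\begin{thm}[Mumford {\cite[Theorem 2.9]{Mu}}]\label{thm:M}
$(X,kL)$ is Chow stable if and only if
\[
 \frac{N\,e(c)}{(n+1)\,dk^n}<\sum_\alpha c_\alpha
\]
for every weighted basis with $c_N>0$.
\end{thm}

For a section $s$ of any line bundle on $X$ and $q\ge1$, define
\[
 c_q(s)=\min\{\,j\ge0\mid t^js\in\overline{\cI_c^{\,q}}\ \text{ on }X\times\Aff^1\,\}\le qc_N .
\]
For a space $E$ of sections define its \emph{total weight}
\[
 w_q(E)=\sum_{j\ge0}\operatorname{codim}_E\{\,s\in E\mid c_q(s)\le j\,\}.
\]
The total weight is at most the sum of the values of $c_q$ on any basis of $E$, and it does
not increase when $E$ is replaced by a subspace.

The class $kL+c_NF-\cE$ is globally generated. Since $\cI_c$ is invariant under the scaling
of $t$, the sections of its $q$-th multiple are spanned by the $t^js$ with $s\in H^0(qkL)$
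and $c_q(s)\le j\le qc_N$. Thus (V1) gives
\begin{equation}\label{eq:w}
 w_q\bigl(H^0(qkL)\bigr)=\frac{e(c)}{(n+1)!}\,q^{n+1}+O(q^n).
\end{equation}

\section{Pencils and the Frobenius morphism}

In this section the ground field $\Bbbk$ has characteristic $p>2$, $X$ is smooth and
projective of dimension $n$, and $H$ is twice a very ample line bundle.

\subsection{General pencils}

Sections $x_i,y_i\in H^0(H)$, $i=1,\dots,n$, define a rational map
\[
 f=\bigl((x_1:y_1),\dots,(x_n:y_n)\bigr):X\dashrightarrow(\PP^1)^n
\]
with Jacobian
\[
 \rho=\bigwedge_{i=1}^n(y_i\,dx_i-x_i\,dy_i)\in H^0(R),\qquad R:=K_X+2nH .
\]
We say that $f$ is a \emph{fold} at a closed point if it is defined there and has the form
$(z_1,\dots,z_n)\mapsto(z_1^2,z_2,\dots,z_n)$ in suitable formal coordinates on the source
and the target. At such a point $\rho$ is $z_1$ times a unit.

\begin{lem}\label{lem:pencil}
Let $Z$ be a finite set of points of $X$, not necessarily closed. For general $x_i,y_i$, the
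section $\rho$ vanishes at no point of $Z$, and outside a closed subset of codimension at
least two the map $f$ is either \'etale or a fold. In particular the divisor of $\rho$ is
reduced.
\end{lem}

\begin{proof}
Fix a closed point $P$. The sections of $H$ realize all $2$-jets at $P$. So $\rho(P)\neq0$
for general pencils, which gives the first claim. The pencils for which $f$ is undefined at
$P$ form a set of codimension two. For the others, the $2$-jet of $f$ at $P$ is arbitrary. The
jets of corank at least two, and those of corank one whose second derivative
$\ker df\otimes\ker df\to\operatorname{coker}df$ vanishes, form a set of codimension at least
two. Every other singular jet is a fold, by the Morse lemma with parameters ($p\ne2$). Hence
the pairs consisting of a point and a tuple of pencils for which $f$ is neither \'etale nor a
fold have codimension at least two. The same is then true in $X$ for a general tuple.
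\end{proof}

\subsection{The span of Frobenius powers}

Fix pencils as in Lemma \ref{lem:pencil}, and let $q$ be a power of $p$. Put
\[
 B=\operatorname{span}\Bigl\{\prod_{i=1}^nx_i^{a_i}y_i^{\,q-1-a_i}\Bigm|0\le a_i<q\Bigr\}
 \subset H^0\bigl(n(q-1)H\bigr).
\]
Let $U\subset H^0(qkL+n(q-1)H)$ be the span of the products $s^qu$ with $s\in V$ and
$u\in B$.

\begin{prop}\label{prop:frob}
\begin{enumerate}
\item We have $\dim B=q^n$. If $\{s_\alpha\}$ and $\{u_\beta\}$ are bases of $V$ and $B$, then
$\{s_\alpha^qu_\beta\}$ is a basis of $U$.
\item $U$ contains $\rho^q\cdot H^0\bigl(q(kL-R)+n(q-1)H\bigr)$.
\item Let $j<q$ be odd. An element of $U$ that is divisible by $\rho^j$ is divisible by
$\rho^{j+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\rho\ne0$, the differentials of the functions $x_i/y_i$ are independent. So their
monomials with exponents less than $q$ form a basis of $\Bbbk(X)$ over $\Bbbk(X)^q$. Therefore
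every rational section of $qkL+n(q-1)H$ can be written uniquely as
\[
 \sigma=\sum_\beta v_\beta^q\,u_\beta
\]
with rational sections $v_\beta$ of $kL$. As $\Bbbk$ is perfect, $\sigma\in U$ if and only if
all $v_\beta$ are regular. This proves (1).

Let $P$ be a closed point where $f$ is defined, and let $\hat{\mathcal O}$ be the completed
local ring of $X$ at $P$. Trivialize the line bundles near $P$. The monomials spanning $B$
form a basis of the completed local ring of $(\PP^1)^n$ at $f(P)$ over its subring of $q$-th
powers. Hence the $v_\beta$ are regular at $P$ exactly when $\sigma$ lies in the
$\hat{\mathcal O}^q$-module generated by the pull-back of that ring. If $f$ is \'etale at
$P$, this module is $\hat{\mathcal O}$. If $f$ is a fold at $P$, it is the
$\Bbbk[[z_1^q,\dots,z_n^q]]$-module generated by $\Bbbk[[z_1^2,z_2,\dots,z_n]]$. Because $q$
is odd, it consists of the power series in which no odd exponent less than $q$ of $z_1$
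occurs.

It follows that if $\sigma$ is regular and divisible by $\rho^q$, then the $v_\beta$ are
regular outside codimension two, and hence everywhere. This is (2). It also follows that the
order of an element of $U$ along any component of $\{\rho=0\}$ is even or at least $q$. As
this divisor is reduced, we obtain (3).
\end{proof}

\section{Uniform Chow stability}

\subsection{Statement of the main theorem}

\begin{thm}\label{thm:main}
For positive integers $n$ and $m$ there is a constant $C_0=C_0(n,m)$ with the following
property. Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed
field of characteristic $\ne2$. Let $L$ be ample, with $d=L^n$, and let $k\ge C_0d^2$. Assume
that
\begin{enumerate}
\item[(a)] $K_X\equiv\kappa L$ with $0\le\kappa\le m$;
\item[(b)] $H=mL$ is twice a very ample line bundle;
\item[(c)] $kL$ is very ample, and $N=h^0(kL)$ satisfies
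\[
 \Bigl|\,N-\frac{dk^n}{n!}\Bigl(1-\frac{n\kappa}{2k}\Bigr)\Bigr|\le m\,d\,k^{n-2}.
\]
\end{enumerate}
Then every weighted basis of $H^0(kL)$ satisfies
\[
 \frac{N\,e(c)}{(n+1)\,dk^n}\le\Bigl(1-\frac1{C_0\,d\,k}\Bigr)\sum_\alpha c_\alpha .
\]
In particular $(X,kL)$ is Chow stable.
\end{thm}

\begin{proof}[Proof that Theorem \ref{thm:main} implies Theorem \ref{thm:intro}]
Here $\kappa$ is $0$ or $1$. It suffices to find $m$, depending only on $n$, for which (b)
holds and (c) holds for all $k\ge m$. Put $j_0=\binom{n+1}2+2$. By the theorem of
Angehrn--Siu \cite{AS}, applied to $j_0L-K_X$, the bundle $j_0L$ is globally generated. By
\cite[Example 1.8.23]{Laz}, $K_X+(n+2)j_0L+A$ is very ample for every nef $A$. Hence $jL$ is
very ample for all $j\ge j_1:=(n+2)j_0+1$.

For such $j$, Kodaira vanishing and very ampleness give
$0\le\chi(jL)=h^0(jL)\le j^nd+n$. Using this for $n+1$ consecutive values of $j$, we bound
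all coefficients of the polynomial $\chi(jL)$ by $d$ times a constant depending on $n$. Its
two leading coefficients are $d/n!$ and $-\kappa d/(2(n-1)!)$. So any sufficiently large even
$m$ will do. The balanced basis is given by Theorem \ref{thm:Z}.
\end{proof}

The rest of this section proves Theorem \ref{thm:main}. Fix a weighted basis.

We may assume that the characteristic is $p>2$. Indeed, in characteristic zero all the data,
including the blow-up that defines $e(c)$, are defined over a finitely generated
$\mathbb Z$-algebra. Reduction at a general closed point preserves smoothness, the basis, very
ampleness, numerical equivalence and all the intersection numbers involved.

Below, $C$ denotes positive constants depending only on $n$ and $m$, and $C_0$ is taken large
enough in terms of them. The symbols $O$ and $o$ refer to $q\to\infty$ with everything else
fixed. We set
\[
 a=(n+2)m,\qquad b=2(n+1)a+4,\qquad
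 \eta=\frac1{4b^nd},\qquad \ep=\frac1{4(nm)^{n-1}d}.
\]

\subsection{Splitting the weights}

We cut the weights at a level $\lambda$ that few of them exceed. For an integer
$\lambda\ge0$ put
\[
 c'_\alpha=(c_\alpha-\lambda)_+,\qquad
 S=\sum_{c_\alpha\le\lambda}c_\alpha,\qquad S'=\sum_\alpha c'_\alpha .
\]

\begin{lem}\label{lem:cut}
One can choose $\lambda$ so that
\[
 \#\{\alpha\mid c_\alpha>\lambda\}\le\eta N\qquad\text{and}\qquad S+S'\ge\tfrac14\eta N\lambda .
\]
\end{lem}

\begin{proof}
Let $\lambda_0\ge0$ be the least integer with the first property. If $\lambda_0=0$, take
$\lambda=0$. Otherwise more than $\eta N$ weights are at least $\lambda_0$. If half of these
are at most $2\lambda_0$, take $\lambda=2\lambda_0$; then $S\ge\eta N\lambda/4$. If not, take
$\lambda=\lambda_0$; then $S'\ge\eta N\lambda/2$.
\end{proof}

Fix such a $\lambda$. Let $W\subset V$ be spanned by the $s_\alpha$ with $c_\alpha\le\lambda$,
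and let $I$ be its base ideal. Let $M$ be its moving part, that is, $kL$ minus the divisor of
$I$ on the normalized blow-up of $I$.

On $X\times\PP^1$ consider the sections $t^js_\alpha$ of $kL+\lambda F$ with
$c_\alpha\le j\le\lambda$. Let $\cJ$ be their base ideal, $\cX$ its normalized blow-up, and
$\cM$ their moving part on $\cX$. Both $M$ and $\cM$ are nef. Over $\Aff^1$ the ideal $\cJ$ is
generated by the $t^{c_\alpha}s_\alpha$ with $c_\alpha\le\lambda$. Over
$\PP^1\setminus\{0\}$ it is the pull-back of $I$. So for any line bundle $A$ on $X$,
\begin{equation}\label{eq:T}
 H^0(q\cM+A)=\bigoplus_{j=0}^{q\lambda}t^j\,T_j(q,A),
\end{equation}
where $T_j(q,A)$ is the space of $s\in H^0(qkL+A)$ with $t^js\in\overline{\cJ^q}$ on
$X\times\Aff^1$. These spaces increase with $j$.

We choose pencils as in Lemma \ref{lem:pencil}, with $Z$ containing the centers of $\cJ$ and
of $\cI_{c'}$. Note that $R\equiv(\kappa+2nm)L$.

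\begin{lem}\label{lem:split}
We have
\[
 \frac{e(c)}{n+1}\le\Bigl(\lambda dk^n-\frac{\cM^{n+1}}{n+1}\Bigr)+\frac{e(c')}{n+1}.
\]
\end{lem}

\begin{proof}
On $X\times\Aff^1$ we have $\cJ\subset\cI_c$, so $c_q\le j$ on $T_j(q,0)$. Hence, by
\eqref{eq:T}, the terms with $j\le q\lambda$ in the definition of $w_q(H^0(qkL))$ add up to at
most $(q\lambda+1)h^0(qkL)-h^0(q\cM)$. We also have $t^\lambda\cI_{c'}\subset\cI_c$, so
$c_q\le c'_q+q\lambda$. Hence the remaining terms add up to at most the total weight of
$H^0(qkL)$ for $c'$. Now apply \eqref{eq:w} and (V1).
\end{proof}

\begin{lem}\label{lem:num}
\begin{enumerate}
\item $dk^n-M^n\le dk^n(\eta+C/k)$. In particular $M^n\ge dk^n/2$.
\item $\cM^iL^{n+1-i}\le i\lambda dk^{i-1}$ for $0\le i\le n+1$.
\item $\cM^{n+1}\ge\lambda M^n$.
\item $(n+1)\,k\,\cM^nL\ge n\,\cM^{n+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Proposition \ref{prop:frob}(1), the products $s_\alpha^qu_\beta$ with
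$s_\alpha\in W$ are $q^n\dim W$ independent sections of $qM+n(q-1)H$. Therefore
\[
 n!\dim W\le(M+nH)^n\le M^n+Cdk^{n-1},
\]
by (V1) and (V3). Since $\dim W\ge(1-\eta)N$, the claim follows from (c).

(2) By (V3), the left side is at most $(kL+\lambda F)^iL^{n+1-i}$.

(3) The section $s_1$ of $kL$ lies in $\cJ$ on all of $X\times\PP^1$. So $\cM-\lambda F$ is
effective, and $\cM^{n+1}\ge\lambda\,\cM^nF=\lambda M^n$.

(4) Let $x>0$ be rational and let $xq$ be an integer. Let $s\in T_{j'}((1+x)q,0)$ with
$j'\le(1+x)j$. For each divisorial valuation $v$ centered on $X\times\Aff^1$,
\[
 (1+x)\bigl(jv(t)+v(s)\bigr)\ge j'v(t)+v(s)\ge(1+x)\,q\,v(\cJ).
\]
Thus $s\in T_j(q,xqkL)$. We sum over $j$, taking $j'=\lfloor(1+x)j\rfloor$. The dimensions of
the $T_{j'}$ increase with $j'$ and are $O(q^n)$, so \eqref{eq:T} gives
\[
 h^0\bigl(q(\cM+xkL)\bigr)\ge\frac{h^0\bigl((1+x)q\cM\bigr)}{1+x}-O(q^n).
\]
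Hence $(\cM+xkL)^{n+1}\ge(1+x)^n\cM^{n+1}$. Differentiate at $x=0$.
\end{proof}

\subsection{The small weights}

The next estimate is the central step.

\begin{prop}\label{prop:small}
We have
\[
 \frac N{dk^n}\Bigl(\lambda dk^n-\frac{\cM^{n+1}}{n+1}\Bigr)
 \le\sum_\alpha\min(c_\alpha,\lambda)-\frac{\ep}{2k}\,S+Cd\lambda k^{n-2}.
\]
\end{prop}

\begin{proof}
If $\lambda=0$, both sides vanish. Assume $\lambda>0$, and put
\[
 G_j=H^0\bigl(\cX,\,q\cM+n(q-1)H-jR\bigr),\qquad g_j=\dim G_j .
\]
Multiplication by $\rho$ embeds $G_{j+1}$ in $G_j$. We construct a subspace
$\cU\subset G_0$ and estimate its dimension from both sides.

\medskip\noindent\emph{Step 1: a lower bound.}
Let $l=\lfloor\ep q/k\rfloor$. In $H^0(n(q-1)H)$, the sections divisible by $s_1^l$ have
codimension
\[
 \frac d{n!}\bigl((nm)^n-(nm-\ep)^n\bigr)q^n+o(q^n)\le\tfrac14q^n+o(q^n).
\]
So for large $q$ we can choose a basis $\{u_\beta\}$ of $B$ in which at least half of the
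members are divisible by $s_1^l$.

Let $c_\alpha\le\lambda$. For every $\beta$ we have
$t^{qc_\alpha}s_\alpha^qu_\beta\in\cJ^q$ on $X\times\Aff^1$. If $u_\beta=s_1^lu'$, a smaller
power of $t$ is enough, because $s_1\in\cJ$:
\[
 t^{(q-l)c_\alpha}s_\alpha^qu_\beta
 =(t^{c_\alpha}s_\alpha)^{q-l}\cdot s_1^l\cdot s_\alpha^lu'\in\cJ^q .
\]
Let $\cU$ be the span of those products $t^js_\alpha^qu_\beta$ that lie in $G_0$. By
\eqref{eq:T} and Proposition \ref{prop:frob}(1),
\begin{equation}\label{eq:lower}
 \dim\cU\ge q^{n+1}\Bigl(\sum_{c_\alpha\le\lambda}(\lambda-c_\alpha)+\frac\ep{2k}\,S\Bigr)-O(q^n).
\end{equation}

\medskip\noindent\emph{Step 2: an upper bound.}
The elements of $\cU$ are polynomials in $t$ with coefficients in $U$. By Proposition
\ref{prop:frob}(3) and \eqref{eq:unit},
\[
 \cU\cap\rho^jG_j\subset\rho^{j+1}G_{j+1}\qquad\text{for odd }j<q .
\]
With $\delta_j=g_j-g_{j+1}$, this gives
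\[
 \dim\cU\le g_q+\delta_0+\delta_2+\dots+\delta_{q-1}.
\]
By Lemma \ref{lem:pencil}, the Jacobian $\rho'$ of another general tuple of pencils vanishes
on no component of the divisor of $\rho$ on $\cX$. As $\cX$ is normal, multiplication by
$\rho'$ induces injections $G_{j+1}/\rho G_{j+2}\to G_j/\rho G_{j+1}$. So the sequence
$\delta_j$ is non-increasing, and
\[
 \delta_2+\delta_4+\dots+\delta_{q-1}\le\tfrac12(\delta_1+\delta_2+\dots+\delta_{q-1})
 =\tfrac12(g_1-g_q).
\]
Moreover $\delta_0=O(q^n)$, by restriction to the divisor of $\rho$. Put $A=\cM+nH$. Since
$g_1\le h^0(qA)$ and $g_q\le h^0(q(A-R))$, we obtain
\begin{equation}\label{eq:upper}
 \dim\cU\le\frac{A^{n+1}+\vol(A-R)}{2\,(n+1)!}\,q^{n+1}+o(q^{n+1}).
\end{equation}

\medskip\noindent\emph{Step 3: comparison with Riemann--Roch.}
Lemma \ref{lem:num}(1)--(3) gives
\[
 \tfrac12\lambda dk^n\le A^{n+1}\le\cM^{n+1}+(n+1)n\,\cM^nH+Cd\lambda k^{n-2}
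\]
and
\[
 \cM^nR\le A^nR\le Cd\lambda k^{n-1}.
\]
We apply Lemma \ref{lem:vol}, then the relation $nH-R/2\equiv-\kappa L/2$, and then Lemma
\ref{lem:num}(4) with $\kappa\ge0$:
\begin{align*}
 \frac{A^{n+1}+\vol(A-R)}2
 &\le A^{n+1}-\frac{n+1}2A^nR+Cd\lambda k^{n-2}\\
 &\le\cM^{n+1}-\frac{(n+1)\kappa}2\,\cM^nL+Cd\lambda k^{n-2}\\
 &\le\Bigl(1-\frac{n\kappa}{2k}\Bigr)\cM^{n+1}+Cd\lambda k^{n-2}.
\end{align*}
Now combine \eqref{eq:lower} and \eqref{eq:upper}, and let $q\to\infty$. Using (c) and
$\cM^{n+1}\le(n+1)\lambda dk^n$, we find
\[
 \sum_{c_\alpha\le\lambda}(\lambda-c_\alpha)+\frac\ep{2k}\,S
 \le\frac N{dk^n}\cdot\frac{\cM^{n+1}}{n+1}+Cd\lambda k^{n-2}.
\]
The proposition follows, because
$\lambda N-\sum_{c_\alpha\le\lambda}(\lambda-c_\alpha)=\sum_\alpha\min(c_\alpha,\lambda)$.
\end{proof}

\subsection{The large weights}

The error in Proposition \ref{prop:small} is proportional to $\lambda$. A few very large
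weights could not be handled in that way, and for them we need an error proportional to the
sum of the weights. A cruder count suffices, because almost all the $c'_\alpha$ vanish and
this makes the gain larger.

\begin{prop}\label{prop:large}
We have
\[
 \frac{N\,e(c')}{(n+1)\,dk^n}\le\Bigl(1-\frac1k\Bigr)S'.
\]
\end{prop}

\begin{proof}
Write $w'_q$ for the total weight with respect to $c'$. We estimate $w'_q(U)$ from both sides.

\medskip\noindent\emph{Step 1: a lower bound.}
Let $q_1=\lfloor(1-a/k)q\rfloor$. The line bundle
\[
 (q-q_1)kL+n(q-1)H-qR
\]
is the sum of $q(aL+nH-R)$ and a bundle taken from a finite set. Since
$aL+nH-R\equiv(2m-\kappa)L$ is ample, it is globally generated for large $q$. Choose a section
$\gamma$ of it that vanishes at no center of $\cI_{c'}$. By Proposition \ref{prop:frob}(2),
the map $s\mapsto\rho^q\gamma s$ embeds $H^0(q_1kL)$ in $U$. By \eqref{eq:unit} and
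$q_1\le q$,
\[
 c'_q(\rho^q\gamma s)=c'_q(s)\ge c'_{q_1}(s).
\]
Hence \eqref{eq:w} gives
\begin{equation}\label{eq:lower2}
 w'_q(U)\ge\Bigl(1-\frac ak\Bigr)^{n+1}\frac{e(c')}{(n+1)!}\,q^{n+1}-O(q^n).
\end{equation}

\medskip\noindent\emph{Step 2: an upper bound.}
Let $l=\lfloor bq/k\rfloor$, so that $l\le q$. As $b>nm$, the bundle $lkL-n(q-1)H$ is globally
generated for large $q$. Choose a section of it that vanishes at no center of $I$. By
\eqref{eq:unit}, multiplication by this section shows that the sections lying in
$\overline{I^l}$ have codimension in $H^0(n(q-1)H)$ at most
\[
 h^0(lkL)-h^0(lM)=\frac{b^n}{n!}\cdot\frac{dk^n-M^n}{k^n}\,q^n+o(q^n)
 \le\Bigl(\frac14+\frac{Cd}k\Bigr)q^n+o(q^n).
\]
Here we used Lemma \ref{lem:num}(1) and the definition of $\eta$. So for large $q$ we can
choose a basis $\{u_\beta\}$ of $B$ in which at least half of the members lie in
$\overline{I^l}$.

For every $\beta$ we have $c'_q(s_\alpha^qu_\beta)\le qc'_\alpha$. The weights $c'$ vanish on
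the basis of $W$, so $I\subset\cI_{c'}$. Hence if $u_\beta\in\overline{I^l}$, then
\[
 t^{(q-l)c'_\alpha}s_\alpha^qu_\beta
 =(t^{c'_\alpha}s_\alpha)^{q-l}\cdot u_\beta\cdot s_\alpha^l\in\overline{\cI_{c'}^{\,q}},
\]
that is, $c'_q(s_\alpha^qu_\beta)\le(q-l)c'_\alpha$. Summing over the basis
$\{s_\alpha^qu_\beta\}$ of $U$, we get
\begin{equation}\label{eq:upper2}
 w'_q(U)\le\Bigl(1-\frac b{2k}\Bigr)S'\,q^{n+1}+O(q^n).
\end{equation}

By \eqref{eq:lower2}, \eqref{eq:upper2} and (c) with $\kappa\ge0$,
\[
 \frac{N\,e(c')}{(n+1)\,dk^n}
 \le\Bigl(1+\frac{n!\,m}{k^2}\Bigr)\Bigl(1-\frac ak\Bigr)^{-n-1}\Bigl(1-\frac b{2k}\Bigr)S'.
\]
By the choice of $b$, the factor in front of $S'$ is at most $1-2/k+C/k^2\le1-1/k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We have $\sum_\alpha\min(c_\alpha,\lambda)+S'=\sum_\alpha c_\alpha$ and $\ep\le1$. So Lemma
\ref{lem:split} and Propositions \ref{prop:small} and \ref{prop:large} give
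\[
 \frac{N\,e(c)}{(n+1)\,dk^n}\le\sum_\alpha c_\alpha-\frac\ep{2k}(S+S')+Cd\lambda k^{n-2}.
\]
By Lemma \ref{lem:cut}, (c), and the definitions of $\eta$ and $\ep$,
\[
 \frac\ep{4k}(S+S')\ge\frac{\ep\eta N\lambda}{16k}\ge\frac{\lambda k^{n-1}}{Cd}.
\]
For $k\ge C_0d^2$ this absorbs the error term. Lemma \ref{lem:cut} also gives
\[
 \sum_\alpha c_\alpha\le S+S'+\eta N\lambda\le5(S+S').
\]
Altogether
\[
 \frac{N\,e(c)}{(n+1)\,dk^n}\le\Bigl(1-\frac\ep{20k}\Bigr)\sum_\alpha c_\alpha .
\]
This is the asserted inequality, and Chow stability follows from Theorem \ref{thm:M}. \qed

\begin{rem}
Proposition \ref{prop:large} needs a Jacobian $\rho$ that does not vanish at prescribed points.
This is impossible at a singular point of $X$, in agreement with the instability of varieties
with points of high multiplicity \cite{Mu}. The pencils depend on the weighted basis, but the
constants depend only on numerical classes. This is why the bound stays the same when $X$
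approaches a singular limit.
\end{rem}

\section{Moduli spaces and degenerations}

Theorem \ref{thm:main} is not confined to characteristic zero. In this section the ground
field is algebraically closed, of any characteristic other than $2$.

\begin{cor}\label{cor:bdd}
Consider a bounded family of smooth polarized varieties $(X,L)$ with $K_X\equiv\kappa L$ and
$\kappa\ge0$. There is $k_0$ such that $(X,kL)$ is Chow stable for all members and all
$k\ge k_0$.
\end{cor}

\begin{proof}
The members have finitely many Hilbert polynomials, and Serre's theorems on very ampleness and
vanishing hold uniformly in the family. So a single $m$ satisfies (a) and (b) of Theorem
\ref{thm:main}, and satisfies (c) for all large $k$.
\end{proof}

Mumford's construction of moduli spaces can now be carried out in all dimensions. In
characteristic zero the quasi-projectivity below is Viehweg's theorem \cite{V}, whose proof
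does not extend to positive characteristic.

\begin{cor}
Let $\mathfrak M$ be an open substack of finite type of the moduli stack of smooth projective
varieties with ample canonical bundle. Then $\mathfrak M$ has a quasi-projective coarse moduli
space. For every large $k$, it is the geometric invariant theory quotient of the scheme of
$k$-canonically embedded members, linearized by the Chow form.
\end{cor}

\begin{proof}
We may fix the Hilbert polynomial. For large $k$ we have
$\mathfrak M=[\mathcal H/PGL_N]$, where $\mathcal H$ is the locally closed subscheme of the
Hilbert scheme that parametrizes the $k$-canonically embedded members. Taking Chow forms
defines an equivariant morphism from $\mathcal H$ to a projective space \cite[\S5.4]{GIT}. It
is injective on closed points, and therefore quasi-affine. By Corollary \ref{cor:bdd} its image
consists of properly stable points. So every point of $\mathcal H$ is properly stable for the
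induced linearization \cite[Proposition 1.18]{GIT}. By \cite[Theorem 1.10]{GIT}, together with
Appendix 1.C there in positive characteristic, $\mathcal H$ has a quasi-projective geometric
quotient. This quotient is the coarse moduli space.
\end{proof}

\begin{rem}
Let $(X_t,L)$ be a polarized degeneration of complex Calabi--Yau manifolds, and fix
$k\ge C(n)(L^n)^2$. By Theorem \ref{thm:intro}, every smooth fiber has a balanced embedding in
the same projective space, canonical up to the unitary group. So balanced embeddings, on which
the construction of \cite{N} rests, are available at a fixed level all the way to a large
complex structure limit. We do not prove that their moment maps approximate the special
Lagrangian fibration. We also leave open the case of characteristic $2$, where general pencils
are not folds, and the question whether the bound on $k$ can be made independent of $L^n$, as
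it is for curves.
\end{rem}

\begin{thebibliography}{99}
\bibitem{AS} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point separation for
adjoint bundles}, Invent. Math. 122 (1995), 291--308.
\bibitem{BH} P. Berglund, T. H\"ubsch, V. Jejjala, V. Mirjani\'c and C. Mishra,
\emph{Balanced metrics know about SYZ}, arXiv:2607.25733.
\bibitem{BL} H. Blum and Y. Liu, \emph{Valuative independence for Calabi--Yau varieties},
arXiv:2604.27890.
\bibitem{De} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.
\bibitem{D1} S. K. Donaldson, \emph{Scalar curvature and projective embeddings, I},
J. Differential Geom. 59 (2001), 479--522.
\bibitem{D2} S. K. Donaldson, \emph{Some numerical results in complex differential geometry},
Pure Appl. Math. Q. 5 (2009), 571--618.
\bibitem{G} D. Gieseker, \emph{Global moduli for surfaces of general type}, Invent. Math. 43
(1977), 233--282.
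\bibitem{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978),
299--316.
\bibitem{Ku} E. Kunz, \emph{Characterizations of regular local rings of characteristic $p$},
Amer. J. Math. 91 (1969), 772--784.
\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem{LM} R. Lazarsfeld and M. Musta\c t\u a, \emph{Convex bodies associated to linear
series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 783--835.
\bibitem{Li} Y. Li, \emph{Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.
\bibitem{Luo} H. Luo, \emph{Geometric criterion for Gieseker--Mumford stability of polarized
manifolds}, J. Differential Geom. 49 (1998), 577--599.
\bibitem{Mu} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977),
39--110.
\bibitem{GIT} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, 3rd ed.,
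Springer, 1994.
\bibitem{N} Y. Nohara, \emph{Lagrangian fibrations and theta functions}, arXiv:math/0604330.
\bibitem{O} Y. Odaka, \emph{The Calabi conjecture and K-stability}, Int. Math. Res. Not.
(2012), 2272--2288.
\bibitem{Pa} R. Pardini, \emph{The Severi inequality $K^2\ge4\chi$ for surfaces of maximal
Albanese dimension}, Invent. Math. 159 (2005), 669--672.
\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is T-duality},
Nuclear Phys. B 479 (1996), 243--259.
\bibitem{T} G. Tian, \emph{On K\"ahler--Einstein metrics on certain K\"ahler manifolds with
$C_1(M)>0$}, Invent. Math. 89 (1987), 225--246.
\bibitem{V} E. Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Springer, 1995.
\bibitem{WX} X. Wang and C. Xu, \emph{Nonexistence of asymptotic GIT compactification}, Duke
Math. J. 163 (2014), 2217--2241.
\bibitem{WY} K. Watanabe and K. Yoshida, \emph{Hilbert--Kunz multiplicity and an inequality
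between multiplicity and colength}, J. Algebra 230 (2000), 295--317.
\bibitem{Z} S. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math.
104 (1996), 77--105.
\end{thebibliography}

\end{document}
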